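\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Inelasticity of multi-solitons for the energy-critical wave equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
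Let $u$ be a global solution of $\Box u=u^5$ in $\R^{1+3}$ which converges, as $t\to+\infty$, to a sum of $N\ge2$ modulated solitons with distinct velocities. We show that $u$ radiates in the opposite time direction: for every $A\in\R$,
$$\int_{|x|>A+|t|}\big(|\partial_tu|^2+|\nabla u|^2\big)\,dx\ge\eta(A,u)>0\quad\text{for all }t\le0 .$$
We assume that the parameters obey polynomial bounds, that two solitons of the largest size have a nonvanishing $1/|x|$ tail, and that no three velocities are collinear. The number and the signs of the solitons are arbitrary, excited states are allowed, and no symmetry, spectral or non-cancellation condition is imposed. In particular, such a collision is never elastic.
\end{abstract}

\section{Introduction}

This paper concerns real-valued solutions of the focusing energy-critical wave equation
\begin{equation}\label{nlw}
\Box u:=\partial_t^2u-\Delta u=u^5,\qquad \vec u=(u,\partial_tu)\in\cH:=\dot H^1(\R^3)\times L^2(\R^3).
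\end{equation}
Let $\Sigma\subset\dot H^1$ be the set of nonzero stationary solutions. It contains the ground state $W=(1+|x|^2/3)^{-1/2}$ and infinitely many sign-changing excited states. For $Q\in\Sigma$, $|\ell|<1$ and $\gamma=(1-|\ell|^2)^{-1/2}$, the Lorentz transform
$$Q_\ell(t,x)=Q\Big(x+\frac{\gamma^2}{\gamma+1}(\ell\cdot x)\ell-\gamma\ell t\Big)$$
is a travelling wave, or soliton. A global solution is called \emph{nonradiative} if
\begin{equation}\label{nonrad}
\lim_{t\to\pm\infty}\int_{|x|>A+|t|}|\nabla_{t,x}u|^2\,dx=0\quad\text{for every }A\in\R .
\end{equation}
Travelling waves are nonradiative. For radial solutions, Duyckaerts, Kenig and Merle \cite{DKM13} proved that there are no other examples besides $0$, and deduced soliton resolution. The absence of elastic collisions is also central in odd higher dimensions \cite{DKM23} and for two-bubble wave maps \cite{JL}.

Does \eqref{nonrad} characterize travelling waves without symmetry? Lei, Ren and Yang \cite{LRY} proposed this statement as a route to the rigidity conjecture for solutions with the compactness property \cite{DKM16}, and proved it for compactly supported perturbations of $0$ or of a travelling wave. The rigidity conjecture in dimension three has since been established by Chen, Holmer and Shen \cite[Corollary 1.6]{CHS}. Refining \cite{DJKM}, they also show that a bounded global solution decomposes into a free wave and solitons with a fixed finite set of velocities \cite[Theorem 2.4]{CHS}. Rigidity says nothing about solutions with several velocities. For these, \eqref{nonrad} would describe an \emph{elastic collision}. Such a collision cannot be ruled out by looking only outside a light cone, where small nonradiative solutions form an infinite-dimensional manifold \cite{CL}.

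The closest results are due to Martel and Merle, in dimension five. They constructed multi-solitons made of ground states and proved that these collide inelastically, for two solitons in \cite{MM18} and for any number in \cite{MM25}. The radiation is computed from the first correction to the solitons, and a non-cancellation condition on the parameters ensures that it does not vanish. In dimension three, multi-solitons were constructed by Kadar \cite{Kadar}. We know of no earlier theorem on their inelasticity.

We allow the profiles to depend on time, since they need not converge in general \cite{CHS2}. Let $\vec Q_\ell[\lambda,y]$ denote the initial data of $\lambda^{-1/2}Q_\ell\big(t/\lambda,(x-y)/\lambda\big)$.

\begin{definition}\label{def}
A solution $u$ is a \emph{pure multi-soliton} at $+\infty$, with distinct velocities $\ell_1,\dots,\ell_N$ in the open unit ball, if
\begin{equation}\label{multi}
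\Big\|\vec u(t)-\sum_{j=1}^N\vec Q^{\,j}(t)_{\ell_j}[\lambda_j(t),x_j(t)]\Big\|_{\cH}\to0\quad\text{as }t\to+\infty .
\end{equation}
Here each $Q^j(t)$ is a continuous curve in a compact subset of $\Sigma$, and $\lambda_j>0$, $x_j$ are $C^1$ with $\dot\lambda_j\to0$ and $\dot x_j\to\ell_j$. The \emph{charges} and the \emph{largest scale} are
$$q_j(t)=\frac{\lambda_j(t)^{1/2}}{4\pi}\int_{\R^3}Q^j(t)^5\,dx,\qquad\lambda(t)=\max_j\lambda_j(t).$$
\end{definition}

In its rest frame, the $j$-th soliton has the tail $q_j/|x|$. The charge of $\pm W$ is nonzero. We set
$$\cE(A)=\liminf_{t\to-\infty}\int_{|x|>A+|t|}|\nabla_{t,x}u|^2\,dx .$$

\begin{theorem}[Energy channels for multi-solitons]\label{main}
Let $u$ be a solution of \eqref{nlw} on $\R\times\R^3$ which is a pure multi-soliton at $+\infty$. Assume that, for some $\delta>0$ and all large $t$,
\begin{itemize}
\item[(i)] $t^{-1/\delta}\le\lambda(t)\le t^{1-\delta}$, and $|x_j(t)-\ell_jt|\le t^{1-\delta}$ for every $j$;
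\item[(ii)] $|q_j(t)|\ge\delta\lambda(t)^{1/2}$ for at least two indices $j$;
\item[(iii)] no three of the $\ell_j$ lie on a line, or all the $q_j$ have the same sign.
\end{itemize}
Then the following statements hold.
\begin{itemize}
\item[(A)] For every $A\in\R$ there exists $\eta>0$ such that, for all $t\le0$,
$$\int_{|x|>A+|t|}|\nabla_{t,x}u|^2\,dx\ge\eta .$$
\item[(B)] More precisely,
$$\limsup_{A\to\infty}\Big(\frac{A}{\lambda(A)}\Big)^5\cE(A)>0 .$$
\end{itemize}
\end{theorem}

\begin{remark}
Assumption (ii) holds for $N\ge2$ ground states with arbitrary signs and comparable scales. Assumption (iii) is void when $N=2$. Nothing is assumed on the linearized operators around the $Q^j$, or on how $u$ was constructed, and no rate is required in \eqref{multi}. The channels in (A) may be arbitrarily far out, whereas the unique continuation method of \cite{LRY} is limited to $A\le0$.
\end{remark}

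\begin{remark}
Theorem \ref{main} does not settle the full classification of nonradiative solutions. We do not treat clusters of solitons with a common velocity, parameters violating (i), configurations with fewer than two dominant charges, or mixed signs together with three collinear velocities. The proof is specific to dimension three.
\end{remark}

\begin{corollary}\label{cor}
Let $u$ be as in Theorem \ref{main}. Then $u$ is not nonradiative, and $u(-t,x)$ is not a pure multi-soliton, whatever the number of solitons and their parameters. Moreover, $\vec u(0)$ is not a compactly supported perturbation of $0$ or of the data of a travelling wave.
\end{corollary}

The radiation we detect comes from the space between the solitons. If (B) fails, then at large scales $u$ looks like a sum $h$ of Coulomb fields of point charges on straight lines. Such a field can be free of radiation at the linear level, for instance when the charges are constant. We therefore study the radiation emitted by the source $h^5$. Each soliton can compensate only finitely many multipoles, and we remove these with rotation operators. What remains is an integral of $h^5$ over null planes. After continuation to complex null planes, this integral has a square-root singularity attached to the fastest soliton, which no multipole can produce.

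The detection of inelasticity through exterior energy comes from \cite{DKM13,MM18}. Our pointwise analysis rests on the reversed Strichartz estimate of Beceanu and Goldberg \cite{BG}, and the scales are selected by P\'olya peaks \cite{Edrei}. The use of complex singularities is in the spirit of Aks's theorem that scattering implies particle production \cite{Aks}. Obstructions of a related kind occur at spatial infinity in general relativity \cite{VK}.

Section \ref{sec2} collects linear estimates and introduces the test functions. In Section \ref{sec3} we bound $u$ away from the solitons, and in Section \ref{sec4} we identify the limit $h$. Section \ref{sec5}, which does not depend on the previous two, shows that $h^5$ radiates. The main results are proved in Section \ref{sec6}.

\section{Preliminaries}\label{sec2}

We write $X=(t,x)$ and $\jb X=1+|X|$. For four-vectors the dot is the Minkowski product $tt'-x\cdot x'$. We put
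$$v_j=\gamma_j(1,\ell_j),\qquad k=(1,\omega)\ \ (\omega\in S^2),\qquad D_\tau=\{t+|x|\ge\tau\},$$
where $\gamma_j=(1-|\ell_j|^2)^{-1/2}$. The set $D_\tau$ contains the future of each of its points. Throughout, $u$ is as in Theorem \ref{main} and $F=u^5$.

\subsection{Local theory and averaged norms}

Solutions belong to $C_t\cH\cap L^5_{t,\mathrm{loc}}L^{10}_x$. We use the standard small data theory, stability theory and finite speed of propagation in this class \cite{KM}. Elements of $\Sigma$ are smooth and satisfy $|Q|\lesssim\jb x^{-1}$, by elliptic regularity for $Q$ and its Kelvin transform (see \cite{DKM16}). The bound is uniform on compact subsets of $\Sigma$.

We also use the following estimate from \cite{BG}, valid on any time interval containing $0$:
\begin{equation}\label{rev}
\|w\|_{L^6_xL^\infty_t}\lesssim\|\vec w(0)\|_\cH+\|\Box w\|_{L^1_tL^2_x}.
\end{equation}
It follows from $TT^*$ and the Hardy--Littlewood--Sobolev inequality, because $\cos(t\sqrt{-\Delta})(-\Delta)^{-1}$ has the kernel $\one_{|x|>|t|}/(4\pi|x|)$. By \eqref{rev}, the small data and stability estimates also hold in $L^6_xL^\infty_t$.

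Fix $t_0$ large. For $t\le t_0$, redefine $\lambda_j(t)=\lambda_j(t_0)$ and $x_j(t)=x_j(t_0)+\ell_j(t-t_0)$. Then $|\dot\lambda_j|\le1$ and $|\dot x_j|\le\ell_*<1$ on $\R$. The local length scale and the soliton cores are
$$\mu(X)=\min_j\big(|x-x_j(t)|+\lambda_j(t)\big),\qquad
\cC_M=\bigcup_j\{t\ge t_0,\ |x-x_j(t)|\le M\lambda_j(t)\}.$$
The function $\mu$ is Lipschitz and $\mu\lesssim\jb X$. Let $\cQ(X)$ be the cylinder $\{|t'-t|\le\mu(X)/100,\ |x'-x|\le\mu(X)/100\}$, on which $\mu$ varies by at most $3\%$. Define
$$[f]_r(X)=\mu(X)^{-3/r}\|f\|_{L^r_xL^\infty_t(\cQ(X))},\qquad
\phi^\sharp(X)=\mu(X)^{-1}\|\phi\|_{L^\infty_xL^1_t(\cQ(X))}.$$
Note that $[f^5]_{6/5}=[f]_6^5$. The advanced solution operator of $\Box$ is
$$\cW f(t,x)=\frac1{4\pi}\int_{\R^3}\frac{f(t+|y-x|,y)}{|y-x|}\,dy .$$

\begin{lemma}\label{avg}
We have
\begin{align}
\iint|f\phi|&\lesssim\iint[f]_{6/5}\,\phi^\sharp,\label{pair}\\
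[\cW f]_6(X)&\lesssim\sup_{X'\in\cQ(X)}\cW\big([f]_{6/5}\big)(X').\label{K}
\end{align}
\end{lemma}

\begin{proof}
By Fubini's theorem, $\iint|f\phi|\lesssim\iint\mu(X)^{-4}\|f\phi\|_{L^1(\cQ(X))}\,dX$. H\"older's inequality then gives \eqref{pair}.

For \eqref{K}, let $c=10^{-4}$ and split the integral defining $\cW f(X')$, $X'\in\cQ(X)$, at $|y'-x'|=c\mu(X)$. Let $Y'$ be a point of the outer part of the future cone of $X'$. Every point $Y$ of the same cone with $|y-y'|\le c\mu(Y')$ satisfies $Y'\in\cQ(Y)$ and $|y-x'|\lesssim|y'-x'|$. Averaging over these $Y$ and using Fubini's theorem, we bound the outer part pointwise by $C\cW([f]_{6/5})(X')$.

For the inner part, cover $\cQ(X)$ by boundedly many cylinders of radius $c\mu(X)$ with centres $X''\in\cQ(X)$. On one of them, the Hardy--Littlewood--Sobolev inequality bounds the $L^6_xL^\infty_t$ norm of the inner part by the $L^{6/5}_xL^\infty_t$ norm of $f$ on the doubled cylinder. The latter is at most $C\mu^{5/2}[f]_{6/5}(Y)$ whenever $|Y-X''|\le2c\mu(X)$. Averaging over such $Y$ on the cone of $X''$ gives the bound $C\mu^{1/2}\cW([f]_{6/5})(X'')$.
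\end{proof}

\subsection{Test waves}

Let $\cT$ be the space of free waves
\begin{equation}\label{test}
\phi(X)=\int_{S^2}\partial_sg(k\cdot X,\omega)\,d\omega,\qquad g\in C_c^\infty\big((0,\infty)\times S^2\big).
\end{equation}
A change of variables on $S^2$ shows that $\cT$ is invariant under Lorentz transformations and under their generators. Each $\phi\in\cT$ is supported in $D_c\cap\{t-|x|\le C\}$ for some $c,C>0$. One integration by parts in the variable $\omega\cdot x$ gives
\begin{equation}\label{testdecay}
|\phi(X)|\lesssim\jb X^{-1}\one_{||t|-|x||\le C}+\jb X^{-2}.
\end{equation}
Moreover $\phi=\partial_t\psi$, where $\psi=\int g(k\cdot X,\omega)\,d\omega$ is supported in $D_c$. All first derivatives of $\psi$ belong to $\cT$, so $\psi$ has finite energy.

\begin{lemma}\label{green}
For every finite-energy free wave $\psi$, we have $(\vec u(t),\vec\psi(t))_\cH\to0$ as $t\to+\infty$. If $\psi$ is supported in $D_A$ and $F\partial_t\psi\in L^1(\R^4)$, then
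$$\Big|\iint F\,\partial_t\psi\Big|\le\cE(A)^{1/2}\|\vec\psi(0)\|_\cH .$$
\end{lemma}

\begin{proof}
By \eqref{multi}, $\vec u(t)$ is bounded for $t\ge0$, and its energy in $\{|x|\ge t-C\}$ tends to zero for every $C$. The first claim follows from Huygens' principle when $\psi$ has compactly supported data, and by density in general. For the second, integrate $\frac d{dt}(\vec u,\vec\psi)_\cH=\int F\partial_t\psi\,dx$. At times $t\le0$, $\psi$ is supported in $\{|x|\ge A+|t|\}$.
\end{proof}

We need test waves that vanish to high order on the lines $\R v_j$. Let $\Omega_j$ be the sum of the squares of the three rotation generators in the rest frame of $v_j$, that is, the angular Laplacian around $\R v_j$. Given $K\ge5$, choose integers $K_j\ge K+2\sum_{i>j}K_i$ and set
\begin{equation}\label{defD}
\Pi_j=\prod_{l=0}^{K_j-1}\big(\Omega_j+l(l+1)\big),\qquad\cD=\Pi_N\cdots\Pi_2\Pi_1 .
\end{equation}
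In the rest frame of $v_j$, the operator $\Pi_j$ annihilates polynomials in $x$ of degree less than $K_j$, and it preserves the order of vanishing at $x=0$. So $\Pi_j\phi$ vanishes to order $K_j$ on $\R v_j$ for every smooth $\phi$. Each later factor $\Pi_i$ lowers this order by at most $2K_i$. Hence, for $\phi\in\cT$, \emph{the function $\cD\phi\in\cT$ vanishes to order $K$ on every line $\R v_j$.}

\section{Size of $u$ away from the solitons}\label{sec3}

We first translate \eqref{multi} into local bounds. Write $u_\tau=\one_{D_\tau}u$.

\begin{lemma}\label{local}
(a) As $t\to\infty$, with $\lambda_j=\lambda_j(t)$,
$$\lambda_j^{1/2}u\big(t+\lambda_js,\,x_j(t)+\lambda_jy\big)-Q^j(t)_{\ell_j}(s,y)\to0$$
in $L^6_yL^\infty_s$ on compact sets.

(b) For every $\epsilon>0$ there is $M$ such that, for all large $\tau$,
$$[u_\tau]_6(X)\le\epsilon\,\mu(X)^{-1/2}\quad\text{whenever }\cQ(X)\not\subset\cC_M .$$
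Also, $[u_\tau]_6\lesssim\mu^{-1/2}$ on $\R^4$ for all large $\tau$.
\end{lemma}

\begin{proof}
By \eqref{multi}, the data of the difference in (a) tend to zero in $(\dot H^1\cap L^6)\times L^2$ on every ball. So (a) follows from stability, finite speed of propagation and \eqref{rev}.

For (b), the region $D_\tau\cap\{t\le\tau/4\}$ is determined by $\vec u(0)$ on $\{|x|\ge\tau/2\}$, where it is small. By the small data theory, the $L^6_xL^\infty_t$ norm of $u$ on this region tends to zero as $\tau\to\infty$. This settles the cylinders contained in $\{t\le\tau/4\}$.

Otherwise $\cQ(X)$ contains a point $X'$ with $t'\ge\tau/4$. Since $\dot\lambda_j\to0$, the condition $\cQ(X)\not\subset\cC_M$ forces $X'\notin\cC_{M/2}$. The ball $B(x',\mu(X')/10)$ then avoids all the balls $B(x_j(t'),M\lambda_j(t')/4)$. By \eqref{multi}, $\vec u(t')$ is arbitrarily small on it in $(\dot H^1\cap L^6)\times L^2$, if $M$ and $\tau$ are large. We cut off the data and apply the small data theory in a domain of dependence containing $\cQ(X)$. The last assertion follows by fixing $\epsilon=1$ and using (a) in the cores.
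\end{proof}

For $\tau$ large, set
\begin{equation}\label{defG}
\kappa=\sup_{t\ge\tau/4}\frac{\lambda(t)}t\le1,\qquad L(X)=\kappa\jb X,\qquad
\cG=\mu^{-5/2}\min\Big(1,\frac L\mu\Big)^{5/4}.
\end{equation}
The next lemma says that $u$ is no larger than the Coulomb field of solitons of size $L$.

\begin{lemma}\label{decay}
For all large $\tau$ we have $u=\cW F$ on $D_\tau$ and, with constants independent of $\tau$,
\begin{equation}\label{mainbound}
[u_\tau]_6\lesssim\frac{L^{1/2}}\mu,\qquad[u_\tau^5]_{6/5}\lesssim\cG,\qquad\cW\cG\lesssim\frac{L^{1/2}}\mu .
\end{equation}
For every $\epsilon>0$ there is $M$ such that, for all large $\tau$,
\begin{equation}\label{outer}
\big[u_\tau^5\,\one_{\R^4\setminus\cC_M}\big]_{6/5}\le\epsilon\,\cG .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1}: integrals over cones. The future light cone of $X$ meets the curve $x=x_j(t)$ at a single point $(t_j,y_j)$, and $|(t_j,y_j)|\lesssim\jb X$. Put $\rho_j(y)=|y-y_j|+\lambda_j(t_j)$, and let $Y=(t_Y,y)$ be on the cone. Clearly $|t_Y-t_j|\le|y-y_j|$. The function $t'-t-|x'-x|$ vanishes on the cone and increases along the curve at a rate at least $1-\ell_*$, so also $|t_Y-t_j|\lesssim|y-x_j(t_Y)|$. Therefore
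$$\mu(Y)\approx\min_j\rho_j(y),\qquad\jb Y\lesssim\jb X+\rho_j(y),\qquad\rho_j(x)\gtrsim\mu(X).$$
For $0<\alpha<1$ and any constant $L>0$, we have the elementary bounds
$$\int\frac{\rho_j^{-2-\alpha}}{|x-y|}\,dy\lesssim\rho_j(x)^{-\alpha},\qquad
\int\frac{\rho_j^{-5/2}\min(1,L/\rho_j)^{5/4}}{|x-y|}\,dy\lesssim\frac{L^{1/2}}{\rho_j(x)} .$$
With $w=\mu^{-3/4}\jb X^{1/4}\gtrsim\mu^{-1/2}$, they imply
\begin{equation}\label{cones}
\cW(\mu^{-5/2})\lesssim\mu^{-1/2},\qquad\cW(\mu^{-2}w)\lesssim w,\qquad
\cW\cG\lesssim\frac{L^{1/2}}\mu+\frac{\kappa^{5/4}}{\mu^{1/2}}\lesssim\frac{L^{1/2}}\mu .
\end{equation}

\textbf{Step 2}: the representation formula. For $t<T$, $u$ is the sum of $\cW(\one_{t<T}F)$ and the free wave with data $\vec u(T)$ at time $T$. The free wave tends weakly to zero as $T\to\infty$, by Lemma \ref{green}. By Lemma \ref{local}, \eqref{K} and \eqref{cones}, $\cW(|u_\tau|^5)$ is locally integrable. Hence $u=\cW(u_\tau^5)$ on $D_\tau$, and $U=[u_\tau]_6$ satisfies
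\begin{equation}\label{Uineq}
U(X)\lesssim\sup_{\cQ(X)}\cW(U^5).
\end{equation}

\textbf{Step 3}: the bounds. By Lemma \ref{local}, $B=\sup U/w$ is finite. Take $\epsilon$ and $M$ as in Lemma \ref{local}(b). If $\cQ(X)\not\subset\cC_M$, then $U^5\le\epsilon^4B\mu^{-2}w$. If $\cQ(X)\subset\cC_M$ and $U(X)\neq0$, then $\mu\le C_ML$, so $U^5\le C_M\kappa^{1/4}\mu^{-2}w$. Thus \eqref{Uineq} and \eqref{cones} give $B\le C\epsilon^4B+C_M\kappa^{1/4}$. Fixing $\epsilon$ small, we find $B\lesssim\kappa^{1/4}$. Together with $U\lesssim\mu^{-1/2}$, this gives $U^5\lesssim\cG$. Using \eqref{Uineq} once more, we obtain $U\lesssim L^{1/2}/\mu$, and \eqref{mainbound} is proved.

Finally, $U^4\lesssim\mu^{-2}\min(1,L/\mu)^2$. Multiplying this by the bound of Lemma \ref{local}(b) gives \eqref{outer}.
\end{proof}

\section{The limit at large scales}\label{sec4}

In this section we suppose that statement (B) fails, that is,
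\begin{equation}\label{contra}
\cE(A)=o\big((\lambda(A)/A)^5\big)\quad\text{as }A\to\infty .
\end{equation}
Let $\rho=\limsup_{t\to\infty}\log\lambda(t)^{1/2}/\log t$. By (i), $\rho$ is finite and $\rho<1/2$. We choose $T_m\to\infty$ and $\epsilon_m\to0$ such that, with $a_m=\lambda(T_m)^{1/2}$,
\begin{equation}\label{peak}
\lambda(T_mt)^{1/2}\le a_m\,t^{\rho}\max(t,t^{-1})^{\epsilon_m}\quad\text{whenever }T_mt\ge t_0 .
\end{equation}
To construct these P\'olya peaks, let $f(s)=\frac12\log\lambda(e^s)-\rho s$, so that $\limsup f(s)/s=0$. Given a small $\epsilon>0$, take $s_0$ very large with $f(s_0)\ge-\epsilon^2s_0$, and let $s_*$ maximize $f(s)-\epsilon|s-s_0|$ on $[\log t_0,\infty)$. Then $f(s)\le f(s_*)+\epsilon|s-s_*|$ for all $s$. Also $s_*\ge s_0/2$, because $f(s)\le\epsilon^2s+C_\epsilon$. We take $T_m=e^{s_*}$.

Define
$$u_m(X)=\frac{T_m}{a_m}u(T_mX),\qquad F_m=\Box u_m=\frac{a_m^4}{T_m^2}u_m^5,\qquad
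q_{j,m}(\tau)=\frac{q_j(T_m\gamma_j\tau)}{a_m}.$$
The cores and the operations $[\,\cdot\,]_r$ and $\sharp$ are rescaled accordingly, with $\mu_m(X)=\mu(T_mX)/T_m$. Fix $c>0$ and apply Lemma \ref{decay} with $\tau=cT_m$. By \eqref{peak}, $\kappa\lesssim_c\sigma_m:=a_m^2/T_m$, and $\sigma_m\to0$. We obtain
\begin{equation}\label{resc}
[\one_{D_c}u_m]_6+\cW\cG_m\lesssim\frac{\jb X^{1/2}}{\mu_m},\qquad[\one_{D_c}F_m]_{6/5}\lesssim\cG_m,
\end{equation}
where
$$\cG_m=\sigma_m^{-1/2}\mu_m^{-5/2}\min\big(1,\sigma_m\jb X/\mu_m\big)^{5/4}.$$
By \eqref{outer}, the part of $F_m$ outside $\cC_M$ obeys the second bound in \eqref{resc} with a constant that is arbitrarily small when $M$ and $m$ are large.

On bounded sets, $\int\cG_m(t,x)\,dx$ is bounded uniformly in $t$ and $m$. Let $\phi$ be bounded, supported in $D_c\cap\{t-|x|\le C\}$, and satisfy \eqref{testdecay}. For large $|X|$ in the support of $\phi^\sharp$ we have $\mu_m\approx|X|$, hence
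\begin{equation}\label{tail}
\phi^\sharp\lesssim|X|^{-2},\qquad\cG_m+[\one_{D_c}u_m]_6^5\lesssim|X|^{-5/2}.
\end{equation}
By \eqref{pair}, $\iint|F_m\phi|$ is therefore bounded uniformly in $m$, and the contribution of the complement of $\cC_M$ is small for large $M$ and $m$.

Next, suppose that $\phi=\partial_t\psi$, where $\psi$ is a finite-energy free wave supported in $D_c$, and that $F_m\phi$ is integrable. Apply Lemma \ref{green} to $T_m\psi(X/T_m)$, whose energy norm is $T_m^{3/2}\|\vec\psi(0)\|_\cH$. By \eqref{contra} and \eqref{peak}, $\cE(cT_m)^{1/2}=o(a_m^5T_m^{-5/2})$. It follows that
\begin{equation}\label{key}
\iint u_m^5\,\phi=o(1)\|\vec\psi(0)\|_\cH,\qquad\text{and in particular}\quad\iint F_m\phi\to0 .
\end{equation}

For $X\in\R^4$, put
$$l_j=v_j\cdot X,\qquad r_j=\sqrt{l_j^2-X\cdot X}.$$
These are the time and the distance to the origin in the rest frame of $v_j$.

\begin{lemma}\label{limit}
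Assume \eqref{contra}. Then $\rho=-n$ for some integer $n\ge0$. Along a subsequence, $q_{j,m}(\tau)\to c_j\tau^{-n}$ locally uniformly on $(0,\infty)$, and
\begin{equation}\label{defh}
u_m\to h=\sum_{j=1}^Nc_j\frac{(l_j+r_j)^{-n}}{r_j}\quad\text{in }L^6_{\rm loc}\Big(\{t+|x|>0\}\setminus\bigcup_j\R v_j\Big).
\end{equation}
At least two of the $c_j$ are nonzero, and if $n\ge1$, then
\begin{equation}\label{cancel}
\sum_jc_j(k\cdot v_j)^{n-1}=0\quad\text{for every null vector }k .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1}: weak convergence. By \eqref{peak}, we may assume that $q_{j,m}\to\bar q_j$ weak-$*$ in $L^\infty_{\rm loc}(0,\infty)$, with $|\bar q_j(\tau)|\lesssim\tau^\rho$. By \eqref{multi},
$$\int_{|x-x_j(t)|\le M\lambda_j(t)}F(t,x)\,dx=\frac{4\pi}{\gamma_j}q_j(t)+\big(O(M^{-2})+o(1)\big)\lambda_j(t)^{1/2},$$
and the same integral of $|F|$ is $O(\lambda_j^{1/2})$. The rescaled cores shrink to the lines $\R v_j$. Letting $m\to\infty$ and then $M\to\infty$, we obtain
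\begin{equation}\label{weak}
\iint F_m\phi\to4\pi\sum_j\int_0^\infty\bar q_j(\tau)\phi(\tau v_j)\,d\tau
\end{equation}
for every $\phi$ as in \eqref{tail} which is continuous at almost every point of each line. For the same reason, $\phi$ may be replaced on the left by translates $\phi(\cdot-Y_m)$ with $Y_m\to0$.

\textbf{Step 2}: uniform convergence. Fix $j$, and let $\tau_m\to\tau_0>0$. Let $Z_m$ be the centre of the rescaled $j$-th soliton at time $\gamma_j\tau_m$, so that $Z_m\to\tau_0v_j$. Take $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$, put $G=\one_{[0,\infty)}\chi$, and consider
$$\phi^0(t,x)=\frac{G(t+|x|)-G(t-|x|)}{|x|}.$$
This is the time derivative of the finite-energy free wave obtained by replacing $G$ with its primitive vanishing on $(-\infty,0]$. After translation by $Z_m$, that wave is supported in a fixed $D_c$. For a small $r_0>0$, write
$$\phi^0=\phi^1+\phi^2,\qquad\phi^1=|x|^{-1}\one_{|t|<|x|<r_0}.$$
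The function $\phi^2$ is bounded, and \eqref{weak} applies to $\phi^2(\cdot-Z_m)$. The limit depends only on $\tau_0$.

Now consider $\phi^1(\cdot-Z_m)$, in coordinates centred at $Z_m$, and let $\lambda'$ be the rescaled size of the $j$-th soliton at $Z_m$. Since $\int\phi^1dt\le2$, we have $(\phi^1)^\sharp\lesssim\mu_m^{-1}$. On the support of $(\phi^1)^\sharp$ we have $|t|\lesssim|x|+\lambda'\approx\mu_m$, because the soliton moves with speed at most $\ell_*$. Hence $\iint\cG_m(\phi^1)^\sharp\lesssim1$, and again the complement of $\cC_M$ contributes little. The support of $\phi^1$ meets $\cC_M$ only within distance $O(M\lambda')$ of $Z_m$, where Lemma \ref{local}(a) applies. Moreover,
$$\frac{\one_{|t|<|x|}}{|x|}=\frac1{2\pi}\int_{S^2}\delta(k\cdot X)\,d\omega,\qquad
\iint Q_{\ell_j}^5\,\delta(k\cdot X)\,dX=\frac1{k\cdot v_j}\int Q^5dx,$$
where $\delta(\cdot)$ denotes the Dirac mass. We conclude that
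$$\iint F_m\,\phi^1(\cdot-Z_m)=b_j\,q_{j,m}(\tau_m)+o(1),\qquad b_j=2\int_{S^2}\frac{d\omega}{k\cdot v_j}>0 .$$
By \eqref{key}, $q_{j,m}(\tau_m)$ has a limit that depends only on $\tau_0$. So $q_{j,m}\to\bar q_j$ locally uniformly, and $\bar q_j$ is continuous. Assumption (ii) at the times $T_m$ shows that at least two of the $\bar q_j$ are nonzero.

\textbf{Step 3}: identification of $\bar q_j$. Write $\omega_j=k\cdot v_j$. By \eqref{key} and \eqref{weak} for $\phi\in\cT$,
\begin{equation}\label{linear}
\sum_j\omega_j^{-1}\bar q_j(s/\omega_j)\quad\text{is independent of }s>0\text{, for each }\omega\in S^2 .
\end{equation}
Put $\bar q_j(\tau)=\tau^\rho f_j(\log\tau)$, with $f_j$ bounded. Taking the Fourier transform in $\log s$ gives
$$(\rho+i\xi)\sum_j\omega_j^{-1-\rho-i\xi}\,\hat f_j(\xi)=0 .$$

If $z\notin\{0,1,2,\dots\}$, the functions $\omega\mapsto\omega_j^z$ are linearly independent. Indeed, restrict them to a great circle on whose plane the $\ell_j$ have distinct projections. As entire functions of the angle, the $\omega_j$ with nonzero projection have simple complex zeros, no two of them have a common zero, and $\omega_j^z$ is singular at the zeros of $\omega_j$. At most one $\omega_j$ has zero projection.

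If $\rho+i\xi_0\notin\{0,-1,-2,\dots\}$, we can thus choose $N$ directions $\omega$ for which the resulting system is invertible near $\xi_0$. Then all the $\hat f_j$ vanish near $\xi_0$. Since some $f_j$ is nonzero, $\rho=-n$ and the $\hat f_j$ are supported at $0$. Being bounded, the $f_j$ are constants $c_j$. For $n\ge1$, \eqref{linear} reduces to \eqref{cancel}.

\textbf{Step 4}: convergence of $u_m$. Let $X$ range over a compact subset of the domain in \eqref{defh}, and use $u_m=\cW F_m$. By \eqref{K} and \eqref{resc}, the part of $F_m$ outside $\cC_M$ gives an arbitrarily small contribution in $L^6$. The future cone of $X$ crosses the $j$-th core at proper time $l_j+r_j+o(1)$. At the scale of that soliton, the cone converges to a null plane. By Lemma \ref{local}(a) and the null plane integral in Step 2, this core contributes
$$r_j^{-1}\bar q_j(l_j+r_j)+O(M^{-2})+o(1),$$
uniformly in $X$. This proves \eqref{defh}.
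\end{proof}

\section{Radiation of a sum of Coulomb fields}\label{sec5}

The following statement involves only the explicit function $h$.

\begin{proposition}\label{obstruction}
Let $n\ge0$, and let $h$ be the function in \eqref{defh}, with at least two nonzero $c_j$ and with \eqref{cancel} if $n\ge1$. Assume that no three of the $\ell_j$ are collinear, or that the nonzero $c_j$ have the same sign. Then, for every $K\ge5$, there is $\phi\in\cT$ which vanishes to order $K$ on all the lines $\R v_j$ and satisfies $\iint h^5\phi\ne0$.
\end{proposition}

We first note that $h$ has a parity. For $n\ge1$ and a four-vector $V$, the expression
$$P(X,V)=\frac{(l+r)^n-(l-r)^n}{2r},\qquad l=X\cdot V,\quad r^2=l^2-(X\cdot X)(V\cdot V),$$
is a polynomial. If $X$ is a future unit timelike vector, then $P(X,V)=\frac n{4\pi}\int_{S^2}(k\cdot V)^{n-1}d\omega$ in the rest frame of $X$. So \eqref{cancel} gives, for all $X$,
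\begin{equation}\label{poly}
\sum_jc_j\frac{(l_j+r_j)^n}{r_j}=\sum_jc_j\frac{(l_j-r_j)^n}{r_j}.
\end{equation}
This is trivially true for $n=0$ as well. Since $(l_j+r_j)(l_j-r_j)=X\cdot X$, it follows that $h(-X)=(-1)^nh(X)$ for spacelike $X$. By this rule $h$ extends to a smooth function on $\R^4\setminus\bigcup\R v_j$, homogeneous of degree $-n-1$. In particular, the integral in Proposition \ref{obstruction} converges absolutely.

The statement is Lorentz invariant. We choose the frame generically and write $v_j=(\gamma_j,p_j)$. After relabelling and a rotation, $c_1\ne0$ and
\begin{equation}\label{frame}
p_1=p\,e_1,\qquad\text{and if $j\ne1$, $c_j\ne0$, then}\quad|p_j|<p,\quad p_j\notin\R e_1 .
\end{equation}
We write $\gamma=\gamma_1$, $\gamma_{1j}=v_1\cdot v_j$ and $\nu=5n+2$.

\subsection{Reduction to null planes}

A \emph{null frame} is a positively oriented triple $(k,e,e')$, where $k$ is future null and $e,e'$ are orthonormal spacelike vectors orthogonal to $k$. Let $G$ be homogeneous of degree $-\nu-3$ and smooth near $\{X\cdot X\le0\}\setminus\{0\}$, as is $h^5$. Define
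$$\Gamma[G](k,e,e')=\int_0^{2\pi}e^{i\nu\theta}\int_\R G(sk+\cos\theta\,e+\sin\theta\,e')\,ds\,d\theta .$$
This function has three invariances. It is homogeneous of degree $-1$ in $k$. It does not change when multiples of $k$ are added to $e$ and $e'$. It is multiplied by a phase when $(e,e')$ is rotated. Also, $\Gamma$ commutes with the action of the Lorentz group. Put
$$\Gamma_h=\Gamma[h^5],\qquad\Xi=\Pi_2\cdots\Pi_N\Gamma_h,$$
with $\Pi_j$ as in \eqref{defD}.

\begin{lemma}\label{rational}
If $\iint h^5\,\cD\phi=0$ for all $\phi\in\cT$, then $\Xi$ is a polynomial in $(k,e,e')$ divided by a power of $k\cdot v_1$.
\end{lemma}

\begin{proof}
Parametrize null directions by $k(\zeta)=(1+|\zeta|^2,2\operatorname{Re}\zeta,2\operatorname{Im}\zeta,1-|\zeta|^2)$, $\zeta\in\mathbb C$. This is affine in $\bar\zeta$, and $\partial_{\bar\zeta}k=e+ie'$ with $e,e'$ orthonormal and orthogonal to $k$. Take $b\in C_c^\infty(\mathbb C)$ and $g\in C_c^\infty(0,\infty)$ with $\int g'(s)s^{-\nu}ds=1$. Let
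$$\phi(X)=\int\partial_{\bar\zeta}^\nu b(\zeta)\,g'(k(\zeta)\cdot X)\,d^2\zeta\in\cT .$$
Then
\begin{align*}
\Phi(X):=\int_0^\infty\phi(RX)R^{-\nu}dR&=\int\partial_{\bar\zeta}^\nu b\;(k\cdot X)_+^{\nu-1}d^2\zeta\\
&=(-1)^\nu(\nu-1)!\int b\;\big((e+ie')\cdot X\big)^\nu\delta(k\cdot X)\,d^2\zeta .
\end{align*}
So $\Phi$ is supported in $\{X\cdot X\le0\}$, away from the singularities of $h$.

The operator $\cD$ commutes with dilations. Integrating first along rays, we get $0=\iint h^5\cD\phi=\int_{S^3}h^5\,\cD\Phi$. The integral over $S^3$ of a function homogeneous of degree $-4$ is Lorentz invariant, so we may integrate by parts. This gives $\int_{S^3}G\Phi=0$ for $G=\Pi_1\cdots\Pi_N(h^5)$.

On the plane $k^\perp$, the function $G\,((e+ie')\cdot X)^\nu$ is homogeneous of degree $-3$. Its integral over the unit sphere may be computed on the cylinder $\{X\cdot X=-1\}$ instead. Thus $\int b\,\Gamma[G]\,d^2\zeta=0$ for every $b$. Since $G$ is real, the orientation of $(e,e')$ is immaterial, and $\Gamma[G]=0$ on all null frames. This means that $\Pi_1\Xi=0$.

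The null frames with $k\cdot v_1=1$ and $e\cdot v_1=e'\cdot v_1=0$ form a copy of $SO(3)$, on which $\Omega_1$ acts as the Laplacian. Its eigenfunctions are polynomials in the matrix entries, so $\Xi$ is a polynomial on this set. For a general frame, the invariances give
$$\Xi(k,e,e')=\frac1{k\cdot v_1}\,\Xi\Big(\frac k{k\cdot v_1},\;e-\frac{e\cdot v_1}{k\cdot v_1}k,\;e'-\frac{e'\cdot v_1}{k\cdot v_1}k\Big).\qedhere$$
\end{proof}

\subsection{Complex null planes}

Let $e_\varphi=\cos\varphi\,e_2+\sin\varphi\,e_3$. We regard $\Gamma_h$ as a function of $(\vartheta,\varphi)$ through the frames
$$k=(1,\cos\vartheta\,e_1+\sin\vartheta\,e_\varphi),\quad e=(0,-\sin\vartheta\,e_1+\cos\vartheta\,e_\varphi),\quad e'=(0,e_1\times e_\varphi).$$
At the point $X=sk+\cos\theta\,e+\sin\theta\,e'$ we have $X\cdot X=-1$. Hence, by \eqref{poly},
\begin{equation}\label{hH}
h=\sum_jc_jH(l_j)=(-1)^n\sum_jc_jH(-l_j),\qquad H(l)=\frac{(\sqrt{1+l^2}-l)^n}{\sqrt{1+l^2}} .
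\end{equation}
With the principal square root, $H$ is holomorphic off the cuts $\pm i[1,\infty)$. It is $O(|l|^{n-1})$ at infinity, and $O(|l|^{-n-1})$ in the right half-plane. We use the first expression in \eqref{hH} for $s\ge0$ and the second for $s\le0$.

Now take $\vartheta=i\beta$ with $\beta\ge0$ and $\varphi$ real, and write $S=\sinh\beta$, $C=\cosh\beta$. We claim that
\begin{equation}\label{safe}
|p_j|S<1\quad\Longrightarrow\quad\operatorname{Re}(k\cdot v_j)>0,\ \text{ and }\ |\operatorname{Im}l_j|<1\text{ whenever }\operatorname{Re}l_j=0 .
\end{equation}
The first assertion holds because $|p_j|C<\gamma_j$. For the second, the spatial part of $X$ is $y+iy'$, where, in the basis $(e_1,e_\varphi,e_1\times e_\varphi)$,
$$y=(Cs,C\cos\theta,\sin\theta),\qquad y'=S(-\cos\theta,s,0).$$
These vectors are orthogonal. With $B=|y'|^2\le S^2(1+s^2)$, we have $|y|^2=1+s^2+B$. If $\operatorname{Re}l_j=0$, then $p_j\cdot y=\gamma_js$, and Bessel's inequality gives
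$$(\operatorname{Im}l_j)^2\le B\Big(|p_j|^2-\frac{\gamma_j^2s^2}{1+s^2+B}\Big)=\frac{B|p_j|^2(1+B)-Bs^2}{1+s^2+B}<1,$$
since $B|p_j|^2<1+s^2$. This proves \eqref{safe}.

The conclusion of \eqref{safe} says that the line $s\mapsto l_j$ passes between the two cuts, from left to right. This is an open condition on $(\vartheta,\varphi)$. Define $\beta_*$ by $p\sinh\beta_*=1$. By \eqref{frame}, $\Gamma_h$ extends holomorphically to a neighbourhood of $i[0,\beta_*)\times\R$. At $\vartheta=i\beta_*$, only the term $j=1$ becomes singular.

Near $\vartheta=i\beta_*$ we use the holomorphic coordinate
$$\epsilon=k\cdot v_1=\gamma-p\cos\vartheta,$$
which vanishes there and is positive for $\beta<\beta_*$. Let $k_*(\varphi)$ be the value of $k$ at $\epsilon=0$, and put
$$m_j(\varphi)=k_*(\varphi)\cdot v_j=\gamma_j-\frac\gamma p\,p_j\cdot e_1-\frac ip\,p_j\cdot e_\varphi .$$
If $j\ne1$ and $c_j\ne0$, then $\operatorname{Re}m_j>0$ for real $\varphi$.

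\begin{lemma}\label{asymp}
There are constants $C_n\ne0$ and $J_j>0$ such that
$$\Gamma_h=\epsilon^{-3/2}\big(M(\varphi)+o(1)\big),\qquad M(\varphi)=C_nc_1^4\sum_{j\ne1,\;c_j\ne0}c_jJ_j\,m_j(\varphi)^{1/2},$$
as $\epsilon\to0$ in a small sector around the positive axis, uniformly for $\varphi$ in a complex neighbourhood of $\R$.
\end{lemma}

\begin{proof}
\textbf{Step 1}: the leading term. The integrand of $\Gamma_h$ is invariant under $(s,\theta)\mapsto(-s,\theta+\pi)$, so we integrate over $|\theta|\le\pi/2$ and multiply by $2$. We have $l_1=\epsilon s+i(1-2\gamma\epsilon+\epsilon^2)^{1/2}\cos\theta$, and thus
$$1+il_1=\epsilon(\gamma\cos\theta+is)+(1-\cos\theta)+O(\epsilon^2).$$
For $\epsilon$ in a small sector, the numbers $1\pm il_1$ stay in a fixed sector that avoids the negative axis. So $l_1$ avoids the cuts, and
\begin{equation}\label{r1}
|r_1|^2=|1+il_1|\,|1-il_1|\approx\big(|\epsilon|\jb s+\theta^2\big)\jb{\epsilon s}.
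\end{equation}
For bounded $s$ and $\theta=O(|\epsilon|^{1/2})$, we have $r_1^2=2\epsilon w+\theta^2+O(\epsilon^2)$, where $w=\gamma+is$.

Put $b=(-i)^nc_1$ and $g=h-b/r_1$. Near $l_1=i$,
$$(\pm r_1-l_1)^n/r_1=(-i)^n/r_1\pm n(-i)^{n-1}+O(r_1).$$
By \eqref{hH} and \eqref{safe}, it follows that $|g|\lesssim\jb{\epsilon s}^{-1}\lesssim|r_1|^{-1}$. Therefore
$$h^5=b^5r_1^{-5}+5b^4r_1^{-4}g+O\big(|r_1|^{-3}\jb{\epsilon s}^{-2}\big).$$
A shift of contour gives $\int r_1^{-5}ds=\epsilon^{-1}\int_\R(1+l^2)^{-5/2}dl$. So the first term contributes $O(|\epsilon|^{-1})$ to $\Gamma_h$. By \eqref{r1}, the last term contributes $O(|\epsilon|^{-1}\log(1/|\epsilon|))$.

In the middle term we rescale $\theta$ by $|\epsilon|^{1/2}$. Dominated convergence applies by \eqref{r1}, and $\int_\R(2\epsilon w+\theta^2)^{-2}d\theta=\frac\pi2(2\epsilon w)^{-3/2}$. We obtain
\begin{equation}\label{lead}
\epsilon^{3/2}\Gamma_h\to\frac{5\pi c_1^4}{2^{3/2}}\,I(3/2),\qquad I(z)=\int_\R g_*(s)\,w^{-z}ds,
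\end{equation}
where $g_*$ is the limit of $g$ as $\epsilon,\theta\to0$. At $\epsilon=\theta=0$ a direct computation gives $X=i(v_1-wk_*)$. Hence
$$g_*(s)=nc_1(-i)^{n-1}+\sum_{j\ne1}c_jH\big(i(\gamma_{1j}-wm_j)\big).$$

\textbf{Step 2}: computation of $I$. The function $g_*$ is bounded, so $I(z)$ is holomorphic for $\operatorname{Re}z>1$. We compute it term by term for $\operatorname{Re}z>n+1$. The constant term gives $0$.

In the $j$-th term, put $y=wm_j$. By \eqref{safe}, the path of integration is a line which crosses the real axis upwards, between $\gamma_{1j}-1$ and $\gamma_{1j}+1$. We bend it around the cut $y=\gamma_{1j}+\cosh\sigma$, $\sigma\ge0$. The values of $H(i(\gamma_{1j}-y))$ above and below this cut are $\pm i^{n+1}e^{\mp n\sigma}/\sinh\sigma$. Therefore
$$I(z)=2i^n\sum_{j\ne1}c_jm_j^{z-1}J(z,\gamma_{1j}),\qquad J(z,a)=\int_0^\infty\frac{\cosh n\sigma}{(a+\cosh\sigma)^z}\,d\sigma .$$

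In terms of Euler's beta function, $J(z,1)=2^{z-1}\mathrm B(z+n,z-n)$, and $\partial_aJ(z,a)=-zJ(z+1,a)$. The Taylor series at $a=1$, followed by Pfaff's transformation, gives for $a\ge1$
\begin{align*}
\frac{J(z,a)}{J(z,1)}&={}_2F_1\Big(z+n,z-n;z+\tfrac12;\frac{1-a}2\Big)\\
&=\Big(\frac{a+1}2\Big)^{-z-n}{}_2F_1\Big(z+n,n+\tfrac12;z+\tfrac12;\frac{a-1}{a+1}\Big).
\end{align*}
We continue these formulas analytically to $z=3/2$. There $\mathrm B(\frac32+n,\frac32-n)$ is finite and nonzero, because $n$ is an integer. The last series converges and has positive terms. The lemma follows from \eqref{lead}, with $J_j$ the value of $J(z,\gamma_{1j})/J(z,1)$ at $z=3/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{obstruction}]
Suppose that $\iint h^5\cD\phi=0$ for all $\phi\in\cT$. By Lemma \ref{rational} and analytic continuation, $\Xi$ is meromorphic in $\epsilon$ at $\epsilon=0$, for each $\varphi$. We compare this with Lemma \ref{asymp}.

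By the invariances of $\Gamma$, each Lorentz generator acts on $\Gamma_h(\vartheta,\varphi)$ as a first order differential operator. Its coefficients are holomorphic where $\sin\vartheta\ne0$, and its principal part is the vector field induced on the sphere of null directions. For $j\ne1$, let us compute the coefficient of $\partial_\epsilon^2$ in $\Omega_j$ at $\epsilon=0$. It is the sum of the squares of the derivatives of $k\cdot v_1$ along the three rotations fixing $v_j$. Let $\vec k$ and $\vec v_1$ be the spatial parts of $k_*$ and $v_1$ in the rest frame of $v_j$. The sum equals
$$(\vec k\cdot\vec k)(\vec v_1\cdot\vec v_1)-(\vec k\cdot\vec v_1)^2=m_j^2(\gamma_{1j}^2-1)-\gamma_{1j}^2m_j^2=-m_j^2 .$$

By Cauchy's estimates, the asymptotic formula of Lemma \ref{asymp} may be differentiated. With $d=2\sum_{j\ge2}K_j$, we find
$$\Xi=\epsilon^{-3/2-d}\Big(c_d\,M(\varphi)\prod_{j\ge2}\big(-m_j(\varphi)^2\big)^{K_j}+o(1)\Big),\qquad c_d\ne0 .$$
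A meromorphic function cannot have a half-integer leading exponent, so the coefficient vanishes. No $m_j$ with $j\ne1$ is identically zero, since the vectors $k_*(\varphi)$ span $v_1^\perp$. Hence $M\equiv0$.

If the nonzero $c_j$ have the same sign, this is impossible, because $\operatorname{Re}m_j^{1/2}>0$.

Suppose instead that no three velocities are collinear, and take $j\ne1$ with $c_j\ne0$. By \eqref{frame}, $m_j=A-iB\cos(\varphi-\varphi_j)$ with $A,B>0$. So $m_j$ has a simple zero $\varphi_0\in\mathbb C$. The vector $k_*(\varphi_0)$ is nonzero, null and orthogonal to the timelike vector $v_1$, so its real and imaginary parts are linearly independent. If $m_i(\varphi_0)=0$ for some $i\ne1,j$, then $v_1,v_i,v_j$ are orthogonal to both parts. They would then lie in a two-dimensional plane, and $\ell_1,\ell_i,\ell_j$ would be collinear. So, when we continue the identity $M\equiv0$ to a neighbourhood of $\varphi_0$, only the term $c_jJ_jm_j^{1/2}$ branches. This forces $c_j=0$, a contradiction.

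Thus $\iint h^5\cD\phi\ne0$ for some $\phi\in\cT$, and $\cD\phi$ is the required test wave.
\end{proof}

\section{Proof of the main results}\label{sec6}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Statement (B)}: Suppose that \eqref{contra} holds, and let $u_m$ and $h$ be given by Lemma \ref{limit}. By (iii), $h$ satisfies the hypotheses of Proposition \ref{obstruction}. Fix $K\ge5$ with $K\delta/2>2+2/\delta$, and let $\phi$ be the test wave given by that proposition. By \eqref{key}, $\iint u_m^5\phi\to0$. We reach a contradiction by showing that
\begin{equation}\label{final}
\iint u_m^5\,\phi\to\iint h^5\phi .
\end{equation}

By \eqref{defh}, the integrals converge on compact sets that avoid the lines $\R v_j$. By \eqref{pair} and \eqref{tail}, the region $|X|\ge R$ contributes $O(R^{-1/2})$, uniformly in $m$. It remains to consider a bounded region near the lines. Let $d(X)$ be the distance to their union, so that $|\phi|\lesssim d^K$.

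On $\{d\le T_m^{-\delta/2}\}$ we use $u_m^5=T_m^2a_m^{-4}F_m$. The functions $F_m$ are bounded in $L^1$ on bounded subsets of $D_c$, and $a_m^{-4}\le T_m^{2/\delta}$ by (i). This region therefore contributes $O(T_m^{2+2/\delta-K\delta/2})=o(1)$.

On $\{T_m^{-\delta/2}\le d\le d_0\}$ we have $\mu_m\approx d$. Indeed, by (i), the rescaled solitons have size $O(T_m^{-\delta})$ and lie within $O(T_m^{-\delta})$ of the lines. By \eqref{pair} and \eqref{resc}, this region contributes at most $C\iint_{d\le2d_0}d^{K-5}=O(d_0^3)$, the integral being over a bounded set.

The integral of $h^5\phi$ converges absolutely. Letting $m\to\infty$, and then $R\to\infty$ and $d_0\to0$, we obtain \eqref{final}. This proves (B).

\smallskip
\textbf{Statement (A)}: The function $\cE$ is nonincreasing, so (B) gives $\cE(A)>0$ for every $A\in\R$. It suffices to treat $A>0$. The energy of $u(t)$ in $\{|x|>A+|t|\}$ is continuous in $t$. If it vanished at some $t_*\le0$, then $\vec u(t_*)$ would vanish in that region. By finite speed of propagation, the exterior energy would vanish for all $t\le t_*$, and $\cE(A)$ would be zero. So the exterior energy is bounded below on $(-\infty,0]$ by a positive constant.
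\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $u$ is nonradiative, then $\cE(A)=0$ by definition. If $u(-t,x)$ is a pure multi-soliton, its energy concentrates in a cone $\{|x|\le\ell|t|\}$ with $\ell<1$, and again $\cE(A)=0$. If $\vec u(0)$ agrees outside $B(0,A)$ with $0$ or with the data of a travelling wave, then $u$ agrees with that solution in $\{|x|>A+|t|\}$, and $\cE(A)=0$ once more. Each case contradicts Theorem \ref{main}.
\end{proof}

\end{document}
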